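\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{int}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{A Convex Open Subset of Symplectic Four-Space That Is Not Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a contractible open subset of the standard symplectic $\R^4$ that is a Liouville manifold, but is not homeomorphic to any Weinstein manifold or Stein surface. Thus a four-dimensional Liouville manifold with the homotopy type of a half-dimensional complex need not be Weinstein, and the symplectic analogue of the Behnke--Stein theorem is false. The main tool is a version of Dimitroglou Rizell's Lagrangian approximation of totally real concordances that respects isotopies and concatenations.
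\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

Symplectic geometry has two notions of convexity for open manifolds, both going back to Eliashberg and Gromov \cite{EG}. A \textbf{Liouville manifold} is an exact symplectic manifold whose Liouville vector field is complete and points transversely out of the members of an exhaustion by compact domains. It is a \textbf{Weinstein manifold} if the vector field is moreover gradient-like for an exhausting Morse function. Weinstein manifolds are the symplectic counterparts of Stein manifolds \cite{CE}, and in both cases the critical points have index at most half the dimension. It is a basic problem to understand the gap between the two notions; see \cite{El18}. We start with what is known about it.

First, there are Liouville manifolds that are not Weinstein. Examples were found by McDuff \cite{McD}, Geiges \cite{Gei}, Mitsumatsu \cite{Mit}, Bowden \cite{Bow}, and Massot, Niederkr\"uger and Wendl \cite{MNW}. All of them have non-zero homology above the middle dimension. In the opposite direction, Eliashberg, Ogawa and Yoshiyasu \cite{EOY} proved that a \emph{stabilised} Liouville manifold, i.e.~a product with $\C$, is symplectomorphic to a Weinstein manifold if it has the homotopy type of a half-dimensional complex. This leaves the question whether the stabilisation is needed:
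\begin{itemize}
\item[(A)] Is a Liouville manifold with the homotopy type of a half-dimensional complex always symplectomorphic to a Weinstein manifold?
\end{itemize}

Second, in complex analysis the corresponding gap closes inside affine space. An increasing union of Stein manifolds need not be Stein \cite{For}, but by the theorem of Behnke and Stein \cite{BS} an increasing union of Stein open subsets of $\C^n$ is. Mark and Tosun \cite{MT} have compared symplectic and complex convexity for compact domains in $\R^4=\C^2$. For open sets, the symplectic analogue of the Behnke--Stein theorem would be a positive answer to the following:
\begin{itemize}
\item[(B)] If an open subset of $(\R^{2n},\omega_0)$ is exhausted by Weinstein domains, is it Weinstein, or at least homeomorphic to a Stein manifold?
\end{itemize}

On the other hand, Lagrangian concordances in dimension four have turned out to be flexible. Dimitroglou Rizell \cite{DR} showed that a totally real concordance can be approximated by a Lagrangian one whose ends are stabilised many times. His idea is to insert many small coils, whose sizes absorb the failure of the Lagrangian condition. The coils are only allowed to grow along the concordance, and this keeps the surface embedded. The result has been used to construct non-regular and non-decomposable concordances \cite{DG1,DG2,Gol}.

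In this work we use the same idea to answer both (A) and (B) negatively in dimension four; see Theorem \ref{thm:main}. The example is obtained by iterating a knotted embedding of a Weinstein domain into itself. In order to stay inside $\R^4$ throughout the iteration, we need the approximation to preserve relations between concordances.

Let $(M,\alpha)$ be a closed contact three-manifold. We write $Z=\R_t\times M$ for its symplectisation, with $\lambda=e^t\alpha$ and $\omega=d\lambda$, and $\tau_c$ for the translation $t\mapsto t+c$. Fix a compatible, translation invariant almost complex structure $J$ that preserves $\ker\alpha$ and sends $\partial_t$ to the Reeb vector field. Put $A=\R_t\times S^1_\theta$, where $S^1=\R/\Z$.

A \textbf{concordance} from a parametrised Legendrian knot $\gamma$ to another one $\gamma'$ is a smooth embedding $f\colon A\to Z$ with $f(t,\theta)=(t,\gamma(\theta))$ for $t\ll0$ and $f(t,\theta)=(t,\gamma'(\theta))$ for $t\gg0$. It is \textbf{totally real} if none of its tangent planes is a complex line. A \textbf{Lagrangian concordance} is the image of a concordance on which $\omega$ vanishes. Isotopies of concordances are constant outside a compact set, and Hamiltonian isotopies of $Z$ are generated by compactly supported vector fields.

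Write $f^c(t,\theta)=\tau_cf(t-c,\theta)$. If $g$ starts where $f$ ends and $T\gg0$, then $f$ and $g^T$ agree along a cylindrical neck. The \textbf{concatenation} $f\odot_Tg$ is equal to $f$ below the neck and to $g^T$ above it. We use the same notation for Lagrangian concordances, and omit $T$ when only the isotopy class matters.

\begin{thm}
\label{thm:approx}
Let $\mathcal F$ be a finite set of totally real concordances. One can assign a Legendrian knot $\Lambda_\gamma$ to each of their ends $\gamma$, and a Lagrangian concordance $L_f$ from $\Lambda_\gamma$ to $\Lambda_{\gamma'}$ to each $f\in\mathcal F$ from $\gamma$ to $\gamma'$, so that the following holds.
\begin{enumerate}
\item The knot $\Lambda_\gamma$ is smoothly isotopic to $\gamma$. There are diffeomorphisms $\kappa_\gamma$ and $\kappa_f$ of $Z$ with
$$\kappa_\gamma(\R\times\gamma)=\R\times\Lambda_\gamma,\qquad \kappa_f(f(A))=L_f,$$
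where $\kappa_f=\kappa_\gamma$ for $t\ll0$ and $\kappa_f=\kappa_{\gamma'}$ for $t\gg0$.
\item If $f,g,k\in\mathcal F$ and $f\odot g$ is isotopic to $k$ through totally real concordances, then $L_f\odot_TL_g$ is Hamiltonian isotopic to $L_k$ for all $T\gg0$.
\end{enumerate}
\end{thm}

For a single concordance, Part (1) is essentially \cite[Theorem 1.1]{DR}. The new statement is Part (2), which is a four-dimensional relative of the theorem of Fuchs and Tabachnikov \cite{FT} on stable isotopy of Legendrian knots. We prove both parts, using explicit formulas for the coils.

We now turn to the applications. Let $V\cong S^1\times D^3$ be the Weinstein domain with one $0$-handle and one $1$-handle. Mazur \cite{Maz} found a knot $K\subset\partial V=S^1\times S^2$, homotopic to $S^1\times\{pt\}$, on which some surgery produces a homology sphere that is not simply connected. By \textbf{tying a knot} in a surface we mean taking its connected sum with the spun trefoil inside a small four-ball. The first application is a knotted Lagrangian concordance that is absorbed by another concordance.

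\begin{thm}
\label{thm:absorb}
There are Legendrian knots $\Lambda,H\subset\partial V$, smoothly isotopic to $K$ and $S^1\times\{pt\}$ respectively, a Lagrangian concordance $C$ from $\Lambda$ to itself, and a Lagrangian concordance $L$ from $\Lambda$ to $H$, such that:
\begin{itemize}
\item a compactly supported diffeomorphism of $\R\times\partial V$ takes $C$ to the cylinder $\R\times\Lambda$ with a knot tied in it;
\item $C\odot_TL$ is Hamiltonian isotopic to $L$ for all $T\gg0$.
\end{itemize}
\end{thm}

The second application is our main result.

\begin{thm}
\label{thm:main}
There are an open subset $U\subset\R^4$ and a primitive $\lambda_U$ of $\omega_0|_U$ with the following properties.
\begin{enumerate}
\item $(U,\lambda_U)$ is a contractible Liouville manifold. It is exhausted by Liouville domains that are Liouville homotopic to Weinstein domains.
\item $U$ is not homeomorphic to any smooth manifold that carries an exhausting Morse function with all indices at most two. In particular, it is not homeomorphic to a Weinstein manifold or to a Stein surface.
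\end{enumerate}
\end{thm}

To our knowledge, this is the first four-dimensional Liouville manifold that fails to be Weinstein although its homotopy type gives no obstruction. The set $U$ is an increasing union $\bigcup_k\Psi^k(X)$, where $X$ is a Weinstein domain and $\Psi$ is a conformally symplectic diffeomorphism of $\R^4$.

\begin{rmk}
The manifold $U$ is not of finite type, and the obstruction comes from its fundamental group at infinity. We do not settle (A) for compact Liouville domains, nor for Liouville manifolds that are diffeomorphic to Stein manifolds.
\end{rmk}

\begin{quest}
Is there an open subset of $(\R^4,\omega_0)$ that is a Liouville manifold and is diffeomorphic to a Stein surface, but is not symplectomorphic to a Weinstein manifold?
\end{quest}

\section{An obstruction at infinity}

The following criterion is an instance of the classical notion of semistability of an end; see \cite[Chapter 16]{Geo}. It is the non-compact version of the restriction on fundamental groups that Gordon \cite{Gor} found for ribbon concordances.

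\begin{prp}
\label{prp:ends}
Let $U$ be a four-manifold exhausted by compact connected domains $X_0\subset\Int X_1\subset X_1\subset\cdots$ with connected boundaries, and put $W_k=X_{k+1}\setminus\Int X_k$. Assume that for every $k$ the maps
$$\pi_1(\partial X_k)\to\pi_1(W_k)\leftarrow\pi_1(\partial X_{k+1})$$
are injective, and that the second one is not surjective. Then $U$ is not homeomorphic to a smooth manifold that carries an exhausting Morse function with all indices at most two.
\end{prp}

\begin{proof}
Write $E_k=U\setminus\Int X_k$. By Seifert--van Kampen, $\pi_1(W_k\cup\dots\cup W_m)$ is an iterated amalgamated product along injective maps, so $\pi_1(W_k)$ injects into it. Letting $m\to\infty$, we see that $\pi_1(\partial X_k)\to\pi_1(E_k)$ is injective for every $k$. Hence
$$\pi_1(E_k)=\pi_1(W_k)\star_{\pi_1(\partial X_{k+1})}\pi_1(E_{k+1})$$
is also amalgamated along injective maps. In such a product the two factors inject, and they meet only in the amalgamated subgroup. Thus $\pi_1(E_{k+1})\to\pi_1(E_k)$ is injective and not surjective. It follows that, for any base point in $E_{k+1}$, the groups $\pi_1(E_k)$ and $\pi_1(E_{k+1})$ have different images in $\pi_1(E_0)$.

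Suppose that $\phi$ is a Morse function as in the statement, transported to $U$ by a homeomorphism. Choose a regular value $c$ with $X_0\subset\{\phi<c\}$, then $k$ with $\{\phi\le c\}\subset\Int X_k$, and then a regular value $c'>c$ with $X_{k+1}\subset\{\phi<c'\}$. We have
$$\{\phi\ge c'\}\subset E_{k+1}\subset E_k\subset\{\phi\ge c\}\subset E_0.$$
The set $\{\phi\ge c\}$ is obtained from $\{\phi\ge c'\}$ by attaching handles of index at least two. So every loop in $E_k$ based at a point of $\{\phi\ge c'\}$ is homotopic inside $E_0$, with fixed base point, to a loop in $E_{k+1}$. This is a contradiction.
\end{proof}

\section{Proof of the applications (Theorems \ref{thm:absorb} and \ref{thm:main})}

In this section $M=\partial V=S^1\times S^2$.

\subsection{Fundamental group computations}

Tying a knot in a surface replaces an unknotted disc $\Delta$ in a four-ball $Q$ by a disc $\Delta'$ that agrees with it near $\partial Q$. Since spinning preserves the knot group \cite[Section 6.1]{Kam}, we have
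$$\pi_1(Q\setminus\Delta')=G=\langle a,b\mid aba=bab\rangle,$$
where $a$ is the image of a generator of $\pi_1(\partial Q\setminus\partial\Delta)=\Z$.

Recall that the \textbf{skeleton} $\Sigma$ of a Liouville domain $X$ is the intersection of the images of $X$ under the backward Liouville flow. The flow identifies $X\setminus\Sigma$ with $(-\infty,0]\times\partial X$.

\begin{lma}
\label{lma:pi1}
Let $X$ be obtained from $V$ by attaching a Weinstein $2$-handle \cite{Wei} along a Legendrian knot smoothly isotopic to $K$, and let $Y=\partial X$. Let $\Sigma'$ be obtained from the skeleton $\Sigma$ of $X$ by tying a knot in its $2$-cell. Then $X$ is contractible, $X\setminus\Sigma'$ retracts onto $Y$, and the map $\pi_1(Y)\to\pi_1(X\setminus\Sigma')$ is injective but not surjective.
\end{lma}

\begin{proof}
The knot $K$ generates $\pi_1(V)$, so $X$ is contractible.

We claim that $\pi=\pi_1(Y)$ is non-trivial. Otherwise $Y=S^3$ by the Poincar\'e conjecture, and the exterior of $K$ is the exterior of a knot in $S^3$ with a surgery equal to $S^1\times S^2$. By Gabai's Property R \cite{Ga87}, this exterior is a solid torus. Then every homology sphere obtained by surgery on $K$ is $S^3$, contrary to the choice of $K$.

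Let $\mu\in\pi=\pi_1(X\setminus\Sigma)$ be a meridian of the $2$-cell. It is represented by the belt circle of the $2$-handle. The simply connected manifold $X$ is built from a collar of $Y$ by attaching a $2$-handle along this circle, followed by handles of higher index. So $\mu$ normally generates $\pi$, and its order $m\in\{2,3,\dots,\infty\}$ is not one.

The inclusion $\partial Q\setminus\partial\Delta\subset Q\setminus\Delta$ is a homotopy equivalence. Hence removing $\Int Q$ from $X\setminus\Sigma$ does not change the fundamental group. By Seifert--van Kampen, $\pi_1(X\setminus\Sigma')$ is the push-out of $\pi\leftarrow\Z\to G$, where $1$ is sent to $\mu$ and to $a$. Therefore
$$\pi_1(X\setminus\Sigma')=\pi\star_{\langle\mu\rangle=\langle a\rangle}G_m,\qquad G_m=G/\langle\!\langle a^m\rangle\!\rangle,\quad G_\infty=G.$$
Abelianising shows that $a$ has order exactly $m$ in $G_m$, so this product is amalgamated along injective maps. Moreover, $G_m$ is not abelian. Indeed, if $\zeta\in\C^*$ has order $m$, then the Burau matrices
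$$a\mapsto\begin{pmatrix}\zeta&1\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\-\zeta&\zeta\end{pmatrix}$$
satisfy the braid relation, have order $m$, and do not commute. Thus $G_m\ne\langle a\rangle$, and $\pi$ is a proper subgroup of the amalgamated product.

Finally, $Q\setminus\Delta$ is homotopy equivalent to a circle, and $H^1(Q\setminus\Delta';\Z)\to H^1(\partial Q\setminus\partial\Delta;\Z)$ is an isomorphism. So the identity of $\partial Q\setminus\partial\Delta$ extends to a map $Q\setminus\Delta'\to Q\setminus\Delta$. Extend it by the identity to a map $X\setminus\Sigma'\to X\setminus\Sigma$, and compose with the projection to $Y$. This is the retraction.
\end{proof}

\subsection{Constructing totally real concordances}

A \textbf{formal totally real concordance} is a concordance $f$ together with a homotopy of fibrewise injective bundle maps $F_r\colon TA\to f^*TZ$, $r\in[0,1]$. We require that $F_0=df$, that $F_1$ has totally real image, and that $F_r=df$ outside a compact set. A totally real concordance is a formal one with the constant homotopy.

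We use Gromov's $h$-principle for totally real embeddings, in its relative and one-parametric forms; see \cite[Section 2.4.5]{Gr86} and \cite[Section 19.4]{EM}. It gives the following.
\begin{itemize}
\item[(H1)] Every formal totally real concordance is isotopic, through formal ones, to a totally real concordance.
\item[(H2)] Two totally real concordances that are isotopic through formal ones are isotopic through totally real ones.
\end{itemize}

\begin{lma}
\label{lma:g}
There is a totally real concordance $g$ from a Legendrian knot $\gamma_0$ smoothly isotopic to $K$ to a Legendrian knot $\gamma_1$ smoothly isotopic to $S^1\times\{pt\}$.
\end{lma}

\begin{proof}
Every knot in $S^1\times S^2$ homotopic to $S^1\times\{pt\}$ is smoothly concordant to it \cite{DNPR,Yil}. So there is a concordance $g$ between Legendrian representatives of the two knot types. Outside a compact set, $(\partial_tg,\partial_\theta g)$ is a complex frame of $g^*TZ$, and $J\partial_tg$ is a nowhere vanishing normal vector field. Let $c$ be the first Chern number of $g^*TZ$, and $e$ the Euler number of the normal bundle, relative to these trivialisations. Both reduce modulo two to the obstruction to extending the real frame $(\partial_tg,\partial_\theta g,J\partial_tg,J\partial_\theta g)$ over $A$. Hence $e\equiv c\pmod2$.

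A Legendrian stabilisation preserves the smooth knot type, lowers the contact framing by one, and changes the rotation number by $\pm1$, with a sign that we can choose. So stabilising one end of $g$ changes $(e,c)$ by $(-1,\pm1)$, and stabilising the other end changes it by $(1,\pm1)$. We may thus assume that $e=c=0$.

Since $c=0$, the complex frame extends over $A$. This gives a totally real bundle map $F_1$, whose normal bundle has relative Euler number zero. The Stiefel manifold $V_2(\R^4)$ is simply connected, so the only obstruction to a homotopy from $dg$ to $F_1$, fixed at the ends, lies in $\pi_2(V_2(\R^4))$. The boundary map of the fibration $SO(2)\to SO(4)\to V_2(\R^4)$ is injective on this group, and it sends the obstruction to the difference $\pm e=0$ of the normal Euler numbers. Hence $g$ is formally totally real, and (H1) applies.
\end{proof}

\begin{lma}
\label{lma:f}
Let $f'$ be the cylinder over $\gamma_0$ with a knot tied in it. There is a totally real concordance $f$, smoothly isotopic to $f'$, such that $f\odot g$ is isotopic to $g$ through totally real concordances.
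\end{lma}

\begin{proof}
The concordance $f'\odot_Tg$ is $g^T$ with a knot tied in it. Slide the ball containing the knot along the surface, into the cylindrical positive end. After a diffeomorphism of $M$, this end is $\R\times S^1\times\{pt\}$. We may therefore assume that the knot is tied in the disc $D^2\times\{pt\}\subset D^2\times S^2$, for a disc $D^2\subset\R\times S^1$.

The light bulb theorem of Gabai \cite{Ga20} includes the following statement: a properly embedded disc in $D^2\times S^2$ that agrees with $D^2\times\{pt\}$ near the boundary, and is homologous to it relative to its boundary circle, is isotopic to it relative to the boundary. Our two discs agree outside a ball, so the theorem applies. As $\operatorname{Diff}(D^2,\partial D^2)$ is connected, $f'\odot_Tg$ is isotopic to $g^T$ as a parametrised concordance, and hence also to $g$.

Transport the constant formal structure of $g$ along this isotopy. We obtain a formal totally real structure on $f'\odot_Tg$ that is formally isotopic to $g$. Let $t_0$ be a level in the neck. Over $[t_0,\infty)\times S^1$ the concordance $f'\odot_Tg$ is totally real, so it has a second formal structure there, namely the constant one. Formal structures on a fixed embedding are sections of a fibration, and these two sections agree for $t\gg0$. Since $[t_0,\infty)\times S^1$ deformation retracts onto $\{t\gg0\}$, they are homotopic relative to $\{t\gg0\}$. By homotopy extension we may assume that the transported structure is constant over $[t_0,\infty)\times S^1$.

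It is then the concatenation of a formal structure on $f'$ with the constant structure on $g$. By (H1), this formal structure on $f'$ is formally isotopic to a totally real concordance $f$. Now $f\odot g$ is formally isotopic to $g$, and (H2) finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:absorb}}

Apply Theorem \ref{thm:approx} to $\mathcal F=\{f,g\}$, and put $\Lambda=\Lambda_{\gamma_0}$, $H=\Lambda_{\gamma_1}$, $C=L_f$ and $L=L_g$. The second property follows from Lemma \ref{lma:f} and Part (2) of that theorem.

By Part (1), the diffeomorphism $\kappa_{\gamma_0}\kappa_f^{-1}$ has compact support and takes $C$ to $\kappa_{\gamma_0}(f(A))$. This surface is compactly supported isotopic to $\kappa_{\gamma_0}(f'(A))$, which is $\R\times\Lambda$ with a knot tied in it. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Lambda,H,C,L$ be as in Theorem \ref{thm:absorb}.

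\emph{Step (I): A model of $\R^4$.} Let $P$ be obtained from $V$ by attaching a Weinstein $2$-handle along $H$, and let $(\widehat P,\omega=d\lambda)$ be its completion. The $1$-handle and the $2$-handle cancel smoothly, so $\partial P=S^3$. The contact structure on $\partial P$ is fillable, hence tight, hence standard \cite{El92}. An exact symplectic four-manifold that is standard at infinity is symplectomorphic to $(\R^4,\omega_0)$, by the theorem of Gromov and McDuff \cite[Theorem 9.4.2]{MS}. We identify $\widehat P$ with $\R^4$.

Let $\phi^c$ be the Liouville flow of $\widehat P$. The map $(t,y)\mapsto\phi^t(y)$ identifies $Z=\R\times\partial V$ with an open subset of $\widehat P$, on which $\phi^c=\tau_c$. Let $\Sigma_V$ be the skeleton of $V$, and let $o$ be the critical point of index two. Its stable manifold is the smooth Lagrangian plane $(\R\times H)\cup\{o\}$. For a Lagrangian concordance $L'$ with positive end $H$, we define the compact set
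$$\Sigma(L')=\Sigma_V\cup L'\cup\{o\}.$$
Note that $\phi^c(\Sigma(L'))=\Sigma(\tau_cL')$.

\emph{Step (II): A Weinstein domain with skeleton $\Sigma(L)$.} After a translation, $L$ is the cylinder over $\Lambda$ in $\{t\le1\}$. Then $D=\Sigma(L)\setminus\Int V$ is a smooth Lagrangian disc attached to $V$ along $\Lambda$. Let $X'$ be the abstract result of attaching a Weinstein $2$-handle to a slight enlargement of $V$ along $\Lambda$, and let $D'$ be the part of its skeleton outside $\Int V$.

The Liouville flows extend the identity of $V$ to a symplectomorphism between neighbourhoods of $V$ in $X'$ and in $\widehat P$, which matches $D'$ with $D$. By the relative Lagrangian neighbourhood theorem, it extends to a symplectomorphism from a neighbourhood of $V\cup D'$ to a neighbourhood of $V\cup D$ that takes $D'$ to $D$. The backward Liouville flow moves $X'$ into the first neighbourhood. Its image is a Weinstein domain $(X,\lambda_X)$ in $\widehat P$, with $d\lambda_X=\omega$ and with skeleton $\Sigma(L)$.

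Since $X$ is contractible, $\lambda_X-\lambda$ is exact on it. So $\lambda_X$ extends to a primitive $\lambda'$ of $\omega$ on $\widehat P$ that equals $\lambda$ outside a compact set. Its Liouville flow $\psi^c$ is complete.

\emph{Step (III): A knotted copy of the skeleton.} Let $\chi$ be a compactly supported diffeomorphism of $Z$ that takes $C$ to $\R\times\Lambda$ with a knot tied in a ball $Q$. Choose $t_0$ so that $Q$ and the support of $\chi$ lie in $\{t<t_0\}$. As $X$ is a neighbourhood of $\Sigma_V$, for $T\gg0$ we have $\phi^{t_0}(V)\subset\Int\phi^T(X)$. We also take $T$ so large that $\tau_TL$ is the cylinder over $\Lambda$ in $\{t\le t_0+1\}$.

Now $\Sigma(C\odot_TL)$ lies in $\Int\phi^T(X)$, and $\chi$ takes it to the skeleton $\Sigma(\tau_TL)$ of $\phi^T(X)$ with a knot tied in its $2$-cell. By Theorem \ref{thm:absorb}, there is a compactly supported symplectomorphism $F$ of $Z$ with $F(C\odot_TL)=L$. Extend it to $\widehat P$ by the identity, and put
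$$X^+=F(\phi^T(X)).$$
Then $\Sigma(L)\subset\Int X^+$, and the pair $(X^+,\Sigma(L))$ is homeomorphic to a pair $(X,\Sigma')$ as in Lemma \ref{lma:pi1}.

\emph{Step (IV): The map $\Psi$.} Since $\Sigma(L)$ is the skeleton of $X$, we have $\psi^{-c}(X)\subset\Int X^+$ for some $c>0$. Define
$$\Psi=\psi^c\circ F\circ\phi^T.$$
This is a diffeomorphism of $\R^4$ with $\Psi^*\omega_0=e^{c+T}\omega_0$ and $X\subset\Int\Psi(X)$.

The cobordism $W=\Psi(X)\setminus\Int X$ is diffeomorphic to $X^+\setminus\Int\psi^{-c}(X)$, which is a deformation retract of $X^+\setminus\Sigma(L)$. By Lemma \ref{lma:pi1}, the map $\pi_1(\partial\Psi(X))\to\pi_1(W)$ is injective and not surjective, and there is a retraction $r\colon W\to\partial\Psi(X)$.

The two boundary components of $W$ are homologous, so $r|_{\partial X}$ has degree $\pm1$ and is surjective on fundamental groups. Both components are diffeomorphic to the same closed three-manifold. Its fundamental group is finitely generated and residually finite, so its surjective endomorphisms are injective; see \cite{AFW}. Hence $r|_{\partial X}$ is injective on $\pi_1$, and so is the inclusion $\partial X\subset W$.

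\emph{Step (V): The open set.} Put $X_k=\Psi^k(X)$ and $U=\bigcup_{k\ge0}X_k$. This is an open subset of $\R^4$. It is contractible, being exhausted by contractible domains. By Step (IV) the exhaustion satisfies the hypotheses of Proposition \ref{prp:ends}, which proves Part (2).

The form $\lambda_k=e^{k(c+T)}(\Psi^k)_*\lambda'$ is a primitive of $\omega_0$ on $\R^4$. Its Liouville vector field is the push-forward under $\Psi^k$ of that of $\lambda'$, so $(X_k,\lambda_k)$ is a Weinstein domain. Choose $\epsilon>0$ so small that the collar $O=\bigcup_{s\in[-\epsilon,0]}\psi^s(\partial X)$ satisfies $\Psi(O)\cap X=\emptyset$. Then the collars $\Psi^k(O)$ are disjoint and form a locally finite family in $U$. Write $\lambda_k-\lambda'=du_k$. Choose cut-off functions $\beta_k$, equal to one near $\Psi^k(O)$, whose supports are disjoint and locally finite in $U$. Put
$$\lambda_U=\lambda'+\sum_{k\ge0}d(\beta_ku_k).$$
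Then $\lambda_U=\lambda_k$ near $\Psi^k(O)$. Its Liouville vector field points transversely out of every $X_k$, so the backward flow is complete. A trajectory needs time $\epsilon$ to cross each collar $\Psi^k(O)$, so the forward flow is complete as well. Finally, the linear interpolation from $\lambda_U$ to $\lambda_k$ is a Liouville homotopy on $X_k$. This proves Part (1). \qed

\section{Constructing the approximation (Proof of Theorem \ref{thm:approx})}

The strategy is that of \cite[Section 4]{DR}. We identify a neighbourhood of a totally real concordance with a piece of a cotangent bundle, and insert growing coils there. We arrange each step to be local in $t$, smooth in parameters and equivariant under translations. This is what gives Part (2).

\subsection{A standard neighbourhood theorem}

Let $(t,\theta,p_t,p_\theta)$ be the coordinates on $T^*A$, and put
$$\lambda_{can}=p_t\,dt+p_\theta\,d\theta,\qquad \rho_c(t,\theta,p)=(t+c,\theta,e^cp),\qquad N_\delta=\{|p_t|,|p_\theta|\le\delta e^t\}.$$
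For a concordance $f$, the one-form $\eta_f=f^*\lambda$ has compact support, because the ends are Legendrian. We equip $T^*A$ with the symplectic form $\omega_f=d(\lambda_{can}+\eta_f)$. The following is a canonical version of the neighbourhood theorem in \cite[Section 4.1]{DR}.

\begin{prp}
\label{prp:chart}
To every totally real concordance $f$ one can assign a map $\Phi_f$ from a neighbourhood of the zero section of $T^*A$ to $Z$, which restricts to $f$ on the zero section and satisfies $\Phi_f^*\omega=\omega_f$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi_{f^c}\circ\rho_c=\tau_c\circ\Phi_f$.
\item[(b)] Whether $\Phi_f$ is defined at $(t,\theta,p)$, and its value there, depend only on the restriction of $f$ to $(t-1,t+1)\times S^1$.
\item[(c)] For a compact smooth family $f_s$ that is constant outside a compact set, there is $\delta>0$ such that the $\Phi_{f_s}$ are embeddings of $N_\delta$ depending smoothly on $s$, and such that the $t$-coordinates of $\Phi_{f_s}(t,\theta,p)$ and $f_s(t,\theta)$ differ by less than one on $N_\delta$.
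\end{enumerate}
\end{prp}

\begin{proof}
We first choose a Lagrangian complement to a totally real plane $\Pi\subset T_zZ$. An orthonormal basis of $\Pi$, for the metric $\omega(\cdot,J\cdot)$, is a complex basis of $T_zZ$. By polar decomposition it is obtained from a unique unitary basis $(u_1,u_2)$ by a positive Hermitian matrix $S$. The real span $\Pi'$ of $Ju_1$ and $Ju_2$ is Lagrangian. It does not depend on the orthonormal basis, it depends smoothly on $\Pi$, and it is unchanged when the metric is rescaled. In the unitary basis we have $\Pi=S\R^2$ and $\Pi'=i\R^2$. These planes are transverse, because the real part of $S$ is positive definite.

Since $\Pi'$ is Lagrangian and transverse to $\Pi$, the form $\omega$ pairs the two planes non-degenerately. For $\Pi=df(T_xA)$ we can thus define an isomorphism $E\colon T^*_xA\to\Pi'$ by $\omega(Ep,df(v))=p(v)$. Put
$$\Phi^0(x,p)=\exp_{f(x)}(Ep),$$
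using a fixed translation invariant metric on $Z$. By construction, the closed form $\sigma=(\Phi^0)^*\omega-\omega_f$ vanishes at all points of the zero section.

Let $\beta$ be the primitive of $\sigma$ given by the fibrewise radial homotopy operator. It also vanishes along the zero section. For $r\in[0,1]$, define $\xi_r$ by $\iota_{\xi_r}(\omega_f+r\sigma)=-\beta$ wherever this two-form is non-degenerate. Let $\Phi_f$ be the time-one flow of $\xi_r$ followed by $\Phi^0$. We define it at those points whose trajectory exists up to time one and changes $t$ by less than one. By Moser's argument, $\Phi_f^*\omega=\omega_f$.

Replacing $f$ by $f^c$ conjugates $\Phi^0$ by $\rho_c$ and $\tau_c$, and multiplies all the forms by $e^c$. This gives (a). The vector field $\xi_r$ at $(x,p)$ depends only on the germ of $f$ at $x$, which gives (b). Over a compact part of $A$, Property (c) is the usual tubular neighbourhood argument. Over each end, $\Phi_f$ is the map assigned to a cylinder, and this map intertwines $\rho_c$ and $\tau_c$. As $N_\delta$ is invariant under $\rho_c$, one $\delta$ works over all of $A$.
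\end{proof}

\subsection{Preparatory constructions}

The first lemma provides a single coil. It is a Legendrian arc that climbs by one unit while its slope stays small.

\begin{lma}
\label{lma:coil}
For every $\epsilon>0$ there are smooth functions $x,y,z$ of $v\in[0,1]$ such that:
\begin{itemize}
\item $z'=yx'$ and $|y|\le\epsilon$;
\item $x$ maps $(0,1)$ into itself, and $x(v)=v$ and $y(v)=0$ outside $(\frac14,\frac34)$;
\item $z=0$ on $[0,\frac14]$, $z=1$ on $[\frac34,1]$, and $z$ is strictly increasing on $[\frac14,\frac34]$;
\item $y'$ and $z'$ have no common zero in $(\frac14,\frac34)$.
\end{itemize}
\end{lma}

\begin{proof}
Let $\beta\colon[0,1]\to[0,1]$ be smooth and positive exactly on $(\frac14,\frac34)$, and put $x(v)=v+\frac18\beta(v)\sin(Nv)$. Then $\sup|x'|=O(N)$, while $I=\int_0^1\beta\,(x')^2dv$ grows like $N^2$. Choose $N$ with $\sup|x'|<\epsilon I$. After a $C^1$-small perturbation supported in $(\frac14,\frac34)$, we may assume that $x$ has finitely many critical points, all non-degenerate. Put $y=\beta x'/I$ and $z(v)=\int_0^vyx'$, so that $z'=\beta\,(x')^2/I$. In $(\frac14,\frac34)$ the function $z'$ vanishes only at the critical points of $x$, and there $y'=\beta x''/I\ne0$.
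\end{proof}

The coils will absorb the $d\theta$-component of $\eta_f$. The other component is dealt with as follows. Write $\eta_f=a\,dt+b\,d\theta$. Given $\delta>0$, a \textbf{gauge} for $f$ is a compactly supported smooth function $h$ on $A$ with
\begin{equation}
\label{eq:gauge}
|\partial_th-a|\le\tfrac12\delta e^t.
\end{equation}
The gauges for $f$ form a convex set. If $\chi(t)$ equals one for $t\le0$ and zero for $t\ge1$, then
\begin{equation}
\label{eq:h}
h(t,\theta)=\chi(t-R)\int_{-\infty}^ta(t',\theta)\,dt'
\end{equation}
is a gauge for $R\gg0$, and one $R$ works for a compact family of concordances. If $h$ is a gauge for $f$, then $h^c(t,\theta)=e^ch(t-c,\theta)$ is a gauge for $f^c$.

We also need the following standard fact.

\begin{lma}
\label{lma:ham}
A smooth family $L_s$ of Lagrangian concordances that is constant outside a compact set is induced by a Hamiltonian isotopy.
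\end{lma}

\begin{proof}
Contracting $\omega$ with the velocity of the family gives a closed one-form on $L_s$ that vanishes near both ends. It is therefore the differential of a function that is zero near the negative end and equal to a constant $c_s$ near the positive end. Extend this function to $Z$, smoothly in $s$, so that it is zero for $t\ll0$ and $c_s$ for $t\gg0$. The Hamiltonian vector field of the extension has compact support and generates the family.
\end{proof}

\subsection{Constructing the Lagrangian concordances}

In Steps (I)--(IV) we fix $\delta>0$ and a compact smooth family of pairs $(f,h)$. Here $f$ is a totally real concordance for which Proposition \ref{prp:chart}(c) holds with this $\delta$, and $h$ is a gauge for $f$. We assume that all $\eta_f$ and $h$ are supported in one compact set. We allow finitely many such families, and choose the same constants for all of them.

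\emph{Step (I): Choosing the sizes of the coils.} Put $q=b-\partial_\theta h$, which has compact support. Choose $B>0$, then $\epsilon>0$ and a positive integer $n$, such that with $w=1/(2n)$ we have
\begin{equation}
\label{eq:const}
|q|,\,|\partial_tq|\le\tfrac14Be^t,\qquad 2B\epsilon\le\delta,\qquad 8Bw\le\delta
\end{equation}
for all pairs in the family. Let $x,y,z$ be given by Lemma \ref{lma:coil} for this $\epsilon$. Divide $S^1$ into the intervals $I_i=[2iw,2(i+1)w]$, where $0\le i<n$. Each of them will carry a rising coil and a falling coil, of sizes
$$\ell^+(t)=Be^t,\qquad \ell_i^-(t)=Be^t+\frac1w\int_{I_i}q(t,\theta)\,d\theta.$$
By \eqref{eq:const}, these functions \emph{and their derivatives} take values in $[\frac12Be^t,\frac32Be^t]$. In particular, all coils grow with $t$.

\emph{Step (II): Inserting the coils.} For $u\in I_i$ we define $\vartheta(u)\in I_i$ and functions $\hat y(t,u)$, $\hat z(t,u)$ as follows, where $v\in[0,1]$:
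\begin{align*}
u&=(2i+v)w\colon&\vartheta&=(2i+x(v))w,&\hat y&=\ell^+y(v),&\hat z&=w\ell^+z(v);\\
u&=(2i+1+v)w\colon&\vartheta&=(2i+1+x(v))w,&\hat y&=-\ell_i^-y(v),&\hat z&=w\ell^+-w\ell_i^-z(v).
\end{align*}
Since $z'=yx'$, we have $\partial_u\hat z=\hat y\,\vartheta'$. Put $\bar q_i(t,\theta)=\int_{2iw}^\theta q(t,\theta')\,d\theta'$ and
$$\zeta(t,u)=(h+\bar q_i)(t,\vartheta(u))+\hat z(t,u),\qquad u\in I_i.$$
Near the endpoints of $I_i$ we have $\vartheta(u)=u$. Near the left endpoint $\hat z=0$. Near the right endpoint $\hat z=-\int_{I_i}q\,d\theta$, so that $\bar q_i+\hat z=\bar q_{i+1}$ there, with indices taken modulo $n$. Hence $\zeta$ is a smooth function on $A$. For the same reason the formulas
\begin{equation}
\label{eq:gamma}
\begin{gathered}
\Gamma(t,u)=(t,\vartheta(u),p_t,p_\theta),\\
p_t=(\partial_th-a+\partial_t\bar q_i)(t,\vartheta(u))+\partial_t\hat z(t,u),\qquad p_\theta=\hat y(t,u),
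\end{gathered}
\end{equation}
define a smooth map $\Gamma\colon A\to T^*A$. Using $\partial_\theta(h+\bar q_i)=b$, we compute
$$d\zeta=(p_t+a)\,dt+(p_\theta+b)\,d\vartheta=\Gamma^*(\lambda_{can}+\eta_f).$$
Thus $\Gamma^*\omega_f=0$. By \eqref{eq:gauge} and \eqref{eq:const},
$$|p_\theta|\le\tfrac32B\epsilon e^t\le\tfrac34\delta e^t,\qquad |p_t|\le\left(\tfrac12\delta+\tfrac12Bw+\tfrac32Bw\right)e^t\le\tfrac34\delta e^t.$$
So $\Gamma$ takes values in $N_\delta$.

\emph{Step (III): The surface is embedded and isotopic to the zero section.} For $r\in[0,1]$, define $\vartheta_r$ like $\vartheta$, with $x$ replaced by $x_r(v)=(1-r)x(v)+rv$. Let $\Gamma_r$ be given by \eqref{eq:gamma} with $\vartheta_r$ in place of $\vartheta$, keeping $\hat y$ and $\hat z$ unchanged. The estimates above still hold, and $\Gamma_0=\Gamma$. We claim that every $\Gamma_r$ is an embedding. It preserves $t$, so it suffices to consider the curves $u\mapsto\Gamma_r(t,u)$.

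Suppose that $\Gamma_r(t,u_1)=\Gamma_r(t,u_2)$. Since $x_r$ maps $(0,1)$ into itself, $u_1$ and $u_2$ lie in the same half of the same interval $I_i$. Let $v_1,v_2$ be their parameters, and let $\ell$ be the size of the coil in this half. The two values of $p_t$ differ by
$$\pm w\,\ell'(t)\,(z(v_1)-z(v_2)).$$
As the coil grows, $\ell'(t)>0$, and so $z(v_1)=z(v_2)$. Then either $v_1=v_2$, or both parameters lie in $[0,\frac14]$, or both lie in $[\frac34,1]$. On these two intervals $x_r$ is the identity, so $v_1=v_2$ in all cases.

The curve is also immersed. If $\vartheta_r'(u)=0$, then $v\in(\frac14,\frac34)$, and
$$\partial_u(p_t,p_\theta)=\pm\left(\ell'(t)z'(v),\,w^{-1}\ell(t)y'(v)\right)\ne0$$
by Lemma \ref{lma:coil}. This proves the claim.

Since $\vartheta_1(u)=u$, the map $\Gamma_1$ is a section of $T^*A$. We extend the isotopy to $r\in[1,2]$ by scaling this section linearly to zero.

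\emph{Step (IV): The ends and the smooth type.} The maps $\Gamma_r$ depend smoothly on $(f,h)$. Their values at a level $t$ depend only on the germs of $\eta_f$ and $h$ along $\{t\}\times S^1$. Replacing $(f,h)$ by $(f^c,h^c)$ preserves the conditions \eqref{eq:const}, and replaces $\Gamma_r(t,u)$ by $\rho_c\Gamma_r(t-c,u)$. Define
$$L(f,h)=\Phi_f(\Gamma(A)).$$
By Steps (II) and (III), this is an embedded Lagrangian annulus in $Z$.

Consider first the cylinder over a Legendrian knot $\gamma$, with the gauge $h=0$. This pair is invariant under translations. By Proposition \ref{prp:chart}(a), so is the isotopy $\Phi_f\circ\Gamma_r$. Its surfaces are therefore cylinders over a smooth isotopy of knots, which ends at $\gamma$. Let $\Lambda_\gamma$ be the knot at $r=0$. It is Legendrian, since the cylinder over it is Lagrangian. Extend the velocity of this isotopy to a translation invariant, time-dependent vector field on $Z$. Its flow from $r=2$ to $r=0$ is a diffeomorphism $\kappa_\gamma$ with $\kappa_\gamma(\R\times\gamma)=\R\times\Lambda_\gamma$.

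Now let $f$ be a concordance from $\gamma$ to $\gamma'$. By Proposition \ref{prp:chart}(b), the isotopy $\Phi_f\circ\Gamma_r$ agrees with the one for the cylinder over $\gamma$ when $t\ll0$, and with the one for $\gamma'$ when $t\gg0$. So $L(f,h)$ is a Lagrangian concordance from $\Lambda_\gamma$ to $\Lambda_{\gamma'}$. Extend the velocity of the isotopy to a vector field on $Z$ that agrees near the two ends with the fields already chosen. This field is bounded in a translation invariant metric. Its flow from $r=2$ to $r=0$ is a diffeomorphism $\kappa_f$ that takes $f(A)$ to $L(f,h)$, and that equals $\kappa_\gamma$ for $t\ll0$ and $\kappa_{\gamma'}$ for $t\gg0$.

\emph{Step (V): Finishing the construction.} It remains to choose the family of pairs. There are finitely many triples $(f,g,k)$ as in Part (2) of Theorem \ref{thm:approx}. For each of them, choose $t_1$ such that $f$ is cylindrical over $\{t\ge t_1\}$ and maps $\{t<t_1\}$ into $\{t<t_1\}$. Similarly, choose $t_2$ such that $g$ is cylindrical over $\{t\le t_2\}$ and maps $\{t>t_2\}$ into $\{t>t_2\}$. Put $T_0=t_1-t_2+4$, and fix a totally real isotopy from $f\odot_{T_0}g$ to $k$. Choose $\delta$ as in Proposition \ref{prp:chart}(c) for these isotopies, for the members of $\mathcal F$, and for the cylinders over their ends.

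The same $\delta$ works for $f\odot_Tg$ for all $T\ge T_0$. Indeed, by Properties (a) and (b), the map $\Phi_{f\odot_Tg}$ agrees with $\Phi_f$ over $\{t\le t_2+T-1\}$, and with $\Phi_{g^T}$ over $\{t\ge t_1+1\}$. If two points of $N_\delta$ do not both lie over one of these regions, then one of them is mapped into $\{t<t_1+2\}$ and the other into $\{t>t_2+T-2\}$. These sets are disjoint, so the map is an embedding.

Choose a gauge $h_f$ for every $f\in\mathcal F$. Then choose $T$ so large that, for each triple, some level of the neck of $f\odot_Tg$ lies at least two units above $t_1$ and the support of $h_f$, and at least two units below $t_2+T$ and the support of $h_g^T$. The sum $h_f+h_g^T$ is then a gauge for $f\odot_Tg$. We join the pairs
$$(f\odot_Tg,\ h_f+h_g^T)\qquad\text{and}\qquad(k,h_k)$$
by a smooth path of pairs, as follows. On the level of concordances, we shorten the neck to $T_0$ and then follow the chosen isotopy. Along this path we use the gauges \eqref{eq:h} with a common $R$. At the beginning and at the end, we interpolate linearly between these gauges and the prescribed ones.

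Carry out Steps (I)--(IV) with one choice of $B$, $\epsilon$, $w$ and $x,y,z$ for all these paths, all pairs $(f,h_f)$, and the cylinders over the ends. Put $L_f=L(f,h_f)$. Part (1) of the theorem is Step (IV). Since the construction is local and equivariant,
$$L(f\odot_Tg,\ h_f+h_g^T)=L_f\odot_TL_g.$$
The path of pairs thus gives a smooth family of Lagrangian concordances from $L_f\odot_TL_g$ to $L_k$, which is constant outside a compact set. Changing $T$ gives another such family. Part (2) now follows from Lemma \ref{lma:ham}. \qed

\begin{thebibliography}{DNPR18}

\bibitem[AFW15]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-Manifold Groups}, European Mathematical Society, 2015.

\bibitem[BS39]{BS} H.~Behnke and K.~Stein, Konvergente Folgen von Regularit\"atsbereichen und die Meromorphiekonvexit\"at, \emph{Math. Ann.} 116 (1939).

\bibitem[Bow12]{Bow} J.~Bowden, Exactly fillable contact structures without Stein fillings, \emph{Algebr. Geom. Topol.} 12 (2012).

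\bibitem[CE12]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and Back}, American Mathematical Society, 2012.

\bibitem[DNPR18]{DNPR} C.~W.~Davis, M.~Nagel, J.~Park and A.~Ray, Concordance of knots in $S^1\times S^2$, \emph{J. Lond. Math. Soc.} 98 (2018).

\bibitem[DR24]{DR} G.~Dimitroglou Rizell, Lagrangian approximation of totally real concordances, arXiv:2408.16614.

\bibitem[DRGa]{DG1} G.~Dimitroglou Rizell and R.~Golovko, Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots, preprint.

\bibitem[DRGb]{DG2} G.~Dimitroglou Rizell and R.~Golovko, Non-regular Lagrangian concordances between Lagrangian fillable Legendrian knots, preprint.

\bibitem[Eli92]{El92} Y.~Eliashberg, Contact 3-manifolds twenty years since J.~Martinet's work, \emph{Ann. Inst. Fourier} 42 (1992).

\bibitem[Eli18]{El18} Y.~Eliashberg, Weinstein manifolds revisited, \emph{Proc. Sympos. Pure Math.} 99 (2018).

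\bibitem[EG91]{EG} Y.~Eliashberg and M.~Gromov, Convex symplectic manifolds, \emph{Proc. Sympos. Pure Math.} 52, Part 2 (1991).

\bibitem[EM02]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-Principle}, American Mathematical Society, 2002.

\bibitem[EOY21]{EOY} Y.~Eliashberg, N.~Ogawa and T.~Yoshiyasu, Stabilized convex symplectic manifolds are Weinstein, \emph{Kyoto J. Math.} 61 (2021).

\bibitem[For76]{For} J.~E.~Forn{\ae}ss, An increasing sequence of Stein manifolds whose limit is not Stein, \emph{Math. Ann.} 223 (1976).

\bibitem[FT97]{FT} D.~Fuchs and S.~Tabachnikov, Invariants of Legendrian and transverse knots in the standard contact space, \emph{Topology} 36 (1997).

\bibitem[Gab87]{Ga87} D.~Gabai, Foliations and the topology of 3-manifolds.~III, \emph{J. Differential Geom.} 26 (1987).

\bibitem[Gab20]{Ga20} D.~Gabai, The 4-dimensional light bulb theorem, \emph{J. Amer. Math. Soc.} 33 (2020).

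\bibitem[Gei94]{Gei} H.~Geiges, Symplectic manifolds with disconnected boundary of contact type, \emph{Internat. Math. Res. Notices} (1994).

\bibitem[Geo08]{Geo} R.~Geoghegan, \emph{Topological Methods in Group Theory}, Springer, 2008.

\bibitem[Gol26]{Gol} R.~Golovko, Non-decomposable Lagrangian endoconcordances and Khovanov homology, arXiv:2608.27316.

\bibitem[Gor81]{Gor} C.~McA.~Gordon, Ribbon concordance of knots in the 3-sphere, \emph{Math. Ann.} 257 (1981).

\bibitem[Gro86]{Gr86} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[Kam17]{Kam} S.~Kamada, \emph{Surface-Knots in 4-Space}, Springer, 2017.

\bibitem[MT20]{MT} T.~E.~Mark and B.~Tosun, On contact type hypersurfaces in 4-space, arXiv:2008.02755.

\bibitem[MNW13]{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, Weak and strong fillability of higher dimensional contact manifolds, \emph{Invent. Math.} 192 (2013).

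\bibitem[Maz61]{Maz} B.~Mazur, A note on some contractible 4-manifolds, \emph{Ann. of Math.} 73 (1961).

\bibitem[McD91]{McD} D.~McDuff, Symplectic manifolds with contact type boundaries, \emph{Invent. Math.} 103 (1991).

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, second edition, American Mathematical Society, 2012.

\bibitem[Mit95]{Mit} Y.~Mitsumatsu, Anosov flows and non-Stein symplectic manifolds, \emph{Ann. Inst. Fourier} 45 (1995).

\bibitem[Wei91]{Wei} A.~Weinstein, Contact surgery and symplectic handlebodies, \emph{Hokkaido Math. J.} 20 (1991).

\bibitem[Yil18]{Yil} E.~Z.~Yildiz, A note on knot concordance, \emph{Algebr. Geom. Topol.} 18 (2018).

\end{thebibliography}

\end{document}
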